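\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Beyond the hypergeometric exponent]{Rational approximations to $\sqrt[3]{2}$ and other algebraic numbers beyond the hypergeometric exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal Pad\'e approximants to $z^{m/n}$ give an effective irrationality measure for $(a/b)^{m/n}$, whose limiting exponent was found by Chudnovsky in 1983. We obtain a strictly smaller effective exponent for all integers $0<b<a$ to which his measure applies. For $\sqrt[3]{2}$ the exponent drops from $2.429709\ldots$ to $2.429698$, and for $\sqrt[3]{3}$ from $2.69266\ldots$ to $2.69053$. The proof uses a large Wronskian formed from the hypergeometric polynomials, which is divisible by high powers of many primes.
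\end{abstract}

\maketitle

\section{Introduction}

This article concerns effective irrationality measures for the numbers $(a/b)^{m/n}$. Baker \cite{Baker} obtained such measures from the hypergeometric polynomials that occur in the diagonal Pad\'e approximants to $z^{m/n}$. His best-known example is
\[
\left|2^{1/3}-\frac pq\right|>\frac{10^{-6}}{|q|^{2.955}}\qquad(p,q\in\mathbb Z,\ q\neq0).
\]

Chudnovsky \cite{Chud} determined the growth of the denominators of these polynomials. He deduced that
\[
\left|2^{1/3}-\frac pq\right|>\frac{c(\epsilon)}{|q|^{2.429709\ldots+\epsilon}}
\]
for every $\epsilon>0$, with an effective $c(\epsilon)>0$. Versions with explicit constants followed, due to Easton, Korobov, Bennett and Voutier, with the exponents $2.795$, $2.5$, $2.45$ and $2.4325$ respectively (see \cite{Easton,Benn,V1} and the history given in \cite{V1}). The last of these comes from \cite[Theorem~2.1]{V1}, a general measure for $(a/b)^{1/3}$ in which Chudnovsky's constant $\pi\sqrt3/6=0.9068\ldots$ is replaced by $0.911$. The multiplicative constant in such measures was later improved in \cite{V2}.

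All these exponents approach Chudnovsky's from above. Voutier \cite{V1} points out that Chudnovsky's exponent is the limit of the method, and to our knowledge no smaller effective exponent has been found for $2^{1/3}$. Other methods do better in other ranges. The theorem of Bombieri and Mueller \cite{BM} is stronger when $a$ is very large and $a-b$ is a suitable power of $a$. Linear forms in logarithms, or the holonomy bounds of Calegari, Dimitrov and Tang \cite{CDT}, can be stronger for roots of high order.

Our aim is to pass below Chudnovsky's exponent in every case. For example, we show that
\[
\left|2^{1/3}-\frac pq\right|>\frac{c}{|q|^{2.429698}}
\quad\text{and}\quad
\left|3^{1/3}-\frac pq\right|>\frac{c}{|q|^{2.69053}}
\]
with an effective $c>0$. The problem of always improving on the usual measure of an Ap\'ery limit is raised in \cite[Section~2]{CDT}. Our results do this for the binomial function.

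The classical argument bounds from below one non-zero integer, a linear form in $p$ and $q$ built from the polynomials of degree $r$. We use instead a Wronskian of size $2h$, where $h$ is about $\delta r$ and $\delta$ is small. Compared with a product of $2h$ linear forms, it is larger by a factor $\delta^{-h^2}e^{O(h^2)}$. But its columns satisfy many linear relations modulo suitable primes, and these give a divisor of size $\delta^{-2h^2}e^{O(h^2)}$. The exponent $2$, on which the whole gain depends, comes from using only multipliers that are invariant under $z\mapsto1/z$.

Replacing linear forms by determinants of linear forms is an idea used by Zudilin \cite{Zud} and Brown \cite{Brown}, with Hankel determinants. We also borrow Crum's reduction of a Wronskian of eigenfunctions \cite{Crum}, a zero estimate of Shidlovsky's type, and Laurent's use of Schwarz's lemma for determinants \cite{Lau}.

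The paper is arranged as follows. The results are stated in Section~2. Section~3 introduces the Wronskian and deals with its non-vanishing. Sections~4 and~5 bound it from below and from above. In Section~6 the two bounds are turned into an irrationality measure. The theorems are then proved in Section~7 and the corollary in Section~8.

\section{Results}

We write $v_\ell$ for the $\ell$-adic valuation, with $v_\ell(\ell)=1$.

\begin{theorem}\label{thm:main}
For integers $0<b<a$, put $d=\min\{v_3(a-b),3/2\}$ and
\[
E=e^{-\pi\sqrt3/6}\,3^{d}\left(a^{1/2}-b^{1/2}\right)^{-2},\qquad
Q=e^{\pi\sqrt3/6}\,3^{-d}\left(a^{1/2}+b^{1/2}\right)^{2}.
\]
Suppose that $E>1$ and that $\kappa_0=\log Q/\log E$ is at most $2$. Put
\[
\eta=3^{-d}(QE)^{-2\kappa_0/(1+\kappa_0^2)}\quad\text{and}\quad
\kappa=\frac{\log Q-\eta}{\log E+\eta}.
\]
Then there is an effectively computable $c_1=c_1(a,b)>0$ such that
\[
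\left|(a/b)^{1/3}-p/q\right|>\frac{1}{c_1|q|^{\kappa+1}}
\]
whenever $p,q\in\mathbb Z$ and $q\ne0$.
\end{theorem}

\begin{remark}
Chudnovsky's exponent is $\kappa_0+1+\epsilon$, and that of \cite[Theorem~2.1]{V1} also exceeds $\kappa_0+1$. Here $\kappa<\kappa_0$. The hypothesis $\kappa_0\le2$ holds whenever either of those results improves on Liouville's theorem. In particular, every exponent in Table~1 of \cite{V1} is lowered.
\end{remark}

Here are some examples.

\begin{corollary}\label{cor:main}
For each $k$ and $\kappa$ in Table~$1$, there is an effectively computable $c_2>0$ such that
\[
\left|\sqrt[3]{k}-p/q\right|>\frac{c_2}{|q|^{\kappa+1}}
\]
whenever $p,q\in\mathbb Z$ and $q\neq0$.
\end{corollary}

\begin{table}[ht]
\begin{center}
\begin{tabular}{||c|c|c|l|l||}\hline
$k$ & $a/b$ & $\kappa$ in \cite{V1} & \multicolumn{1}{c|}{$\kappa_0$} & \multicolumn{1}{c||}{$\kappa$}\\ \hline
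$2$  & $128/125$ & $1.4325$ & $1.429709\ldots$ & $1.429698$\\ \hline
$3$  & $9/8$     & $1.6974$ & $1.69266\ldots$  & $1.69053$\\ \hline
$15$ & $25/24$   & $1.4964$ & $1.49315\ldots$  & $1.49302$\\ \hline
$30$ & $10/9$    & $1.6689$ & $1.66439\ldots$  & $1.66282$\\ \hline
$52$ & $16/13$   & $1.8901$ & $1.88381\ldots$  & $1.88034$\\ \hline
$60$ & $16/15$   & $1.5670$ & $1.56329\ldots$  & $1.56286$\\ \hline
$70$ & $35/32$   & $1.6314$ & $1.62721\ldots$  & $1.62688$\\ \hline
\end{tabular}
\end{center}
\caption{Exponents for $\sqrt[3]{k}$}
\end{table}

The method applies to roots of any order. For $n\ge3$ and each prime $\ell\mid n$, put
\[
e_\ell=v_\ell(n)+\frac1{\ell-1},\qquad d_\ell=\min\{v_\ell(a-b),e_\ell\},
\]
and let
\[
\mu_n=\prod_{\ell\mid n}\ell^{1/(\ell-1)},\qquad
\mathcal N=\prod_{\ell\mid n}\ell^{d_\ell},\qquad
\chi_n=\frac{\pi}{\varphi(n)}\sum_{\substack{1\le j<n/2\\ (j,n)=1}}\cot\frac{\pi j}{n}.
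\]

\begin{theorem}\label{thm:gen}
Let $0<m<n$ be coprime integers with $n\ge3$. For integers $0<b<a$, put
\[
E=e^{-\chi_n}\mathcal N\left(a^{1/2}-b^{1/2}\right)^{-2},\qquad
Q=e^{\chi_n}\mathcal N^{-1}\left(a^{1/2}+b^{1/2}\right)^{2}.
\]
Suppose that $E>1$, and put
\[
\eta=\frac1{n^2QE}\quad\text{and}\quad\kappa=\frac{\log Q-\eta}{\log E+\eta}.
\]
Then there is an effectively computable $c_3=c_3(a,b,m,n)>0$ such that
\[
\left|(a/b)^{m/n}-p/q\right|>\frac1{c_3|q|^{\kappa+1}}
\]
whenever $p,q\in\mathbb Z$ and $q\neq0$.
\end{theorem}

Again the value $\eta=0$ corresponds to Chudnovsky's exponent (see \cite{Chud} and \cite[Section~2]{V2}). For $n=3$ the two definitions of $E$ and $Q$ agree.

\begin{remark}
The statement one would really like is an effective form of Roth's theorem, that is, the same inequalities for every $\kappa>1$. We do not prove this, and our gain is numerically small. Nor have we computed $c_1$, $c_2$ or $c_3$. The proof needs $|q|$ to be very large, so the explicit bounds of \cite{V1,V2} remain the ones to use for solving equations.
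\end{remark}

\section{A Wronskian of Hypergeometric Polynomials}

From now on we use the notation of Theorem~\ref{thm:gen} and put $\nu=m/n$. For integers $s\ge0$, let
\begin{equation}\label{eq:A}
A_s(z)=\sum_{j=0}^s\binom{s+\nu}{s-j}\binom{s-\nu}{j}z^j
=\sum_{j=0}^s\binom{s+\nu}{s-j}\binom{s+j}{j}z^j(1-z)^{s-j},
\end{equation}
and let $B_s(z)$ be the same polynomial with $-\nu$ in place of $\nu$. These are $\binom{s-\nu}{s}$ times the polynomials $X_{m,n,s}$ and $Y_{m,n,s}$ of \cite{V1}. Their coefficients lie in $\mathbb Z[1/n]$. Put
\[
x=\frac{1+z}{1-z},\qquad y=\frac{z}{(1-z)^2}=\frac{x^2-1}{4},\qquad
\theta=z\frac{d}{dz}=2y\frac{d}{dx}.
\]
The two sums in \eqref{eq:A} are standard expansions of a Jacobi polynomial \cite[(4.3.2), (4.21.2)]{Sz}:
\[
\frac{A_s(z)}{(1-z)^s}=P_s^{(\nu,-\nu)}(x),\qquad
\frac{B_s(z)}{(1-z)^s}=P_s^{(-\nu,\nu)}(x)=(-1)^sP_s^{(\nu,-\nu)}(-x).
\]

For constants $U$ and $V$, let
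\[
f_s=(1-z)^{-s}\bigl(Uz^\nu A_s(z)-VB_s(z)\bigr).
\]
The recurrence, the differentiation formula and the differential equation for the Jacobi polynomials \cite[(4.5.1), (4.5.7), (4.2.1)]{Sz} become
\begin{align}
(2s+1)xf_s&=(s+1)f_{s+1}+\frac{s^2-\nu^2}{s}f_{s-1}\qquad(s\geq1),\label{eq:rec}\\
(2\theta-\nu)f_s&=(s+1)(f_{s+1}-xf_s),\label{eq:der}\\
\theta(\theta-\nu)f_s&=s(s+1)yf_s.\label{eq:ode}
\end{align}
We single out the two cases
\[
f_s^+=(1-z)^{-s}B_s,\qquad f_s^-=(1-z)^{-s}(z^\nu A_s-B_s).
\]
The Pad\'e remainder formula (\cite[(4.2)]{Chud}, \cite[Lemma~5.4]{V1}), written with Euler's integral, states that for $0<z<1$,
\begin{multline}\label{eq:rem}
f_s^-=-\nu(1-z)\binom{s-\nu}{s}\binom{s+\nu}{s}\\
\times\int_0^1\left(\frac{(1-z)t(1-t)}{1-(1-z)t}\right)^s\frac{dt}{(1-(1-z)t)^{1-\nu}}.
\end{multline}
In particular, $f_s^-$ vanishes to order $s+1$ at $z=1$.

Let $r$ and $h$ be integers with $1\le h\le r/50$, and consider the $2h$ functions
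\[
g_i^{\pm}=(1-z)^{r+2h-1}y^if_{r\pm1}\qquad(0\le i<h).
\]
Each has the form $Uz^\nu A-VB$ with $A,B\in\mathbb Z[1/n][z]$. We define $W_h$ to be the determinant with these functions as column labels and with entries
\[
\frac{z^j}{j!}\frac{d^jg_i^\pm}{dz^j}=\binom{\theta}{j}g_i^\pm\qquad(0\le j<2h).
\]
It is a polynomial in $z$, $Uz^\nu$ and $V$ with coefficients in $\mathbb Z[1/n]$.

We shall need a second expression for it. Put $G(k)=\prod_{0\le i<k}i!$, $u_s=s(s+1)$ and
\[
\mathcal S=\{r-2h+1,\ r-2h+3,\ \ldots,\ r+2h-1\}.
\]
Let $D$ be the determinant whose rows, indexed by $s\in\mathcal S$, are
\[
\left(f_s,\ \theta f_s,\ u_sf_s,\ u_s\theta f_s,\ \ldots,\ u_s^{h-1}f_s,\ u_s^{h-1}\theta f_s\right).
\]

\begin{lemma}\label{lem:identity}
We have $W_h=z^{h(h-1)}(1-z)^{h(2h-1)}P(z,Uz^\nu,V)$, where $P$ is a polynomial with coefficients in $\mathbb Z[1/n]$, of degree at most $2hr+h$ in its first variable. Moreover,
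\begin{equation}\label{eq:P}
P(z,Uz^\nu,V)=\frac{\lambda}{G(2h)}(1-z)^{2hr+h}D
\end{equation}
for a rational number $\lambda$ with $|\lambda|=16^{-h^2}e^{O(h)}$.
\end{lemma}

\begin{proof}
The determinant $G(2h)W_h$ is the Wronskian of the $g_i^\pm$ with respect to $\theta$. So it is $(1-z)^{2h(r+2h-1)}$ times the Wronskian of the $y^if_{r\pm1}$.

Using \eqref{eq:rec} twice, we can write $yf_s$ as a rational linear combination of $f_{s+2}$, $f_s$ and $f_{s-2}$, in which $f_{s\pm2}$ have coefficients $1/16+O(1/s)$. Hence $y^if_{r\pm1}$ is a combination of $f_{r\pm(2i+1)}$ and of the $f_s$ with $s\in\mathcal S$ and $|s-r|<2i+1$. This change of basis is triangular, and its determinant $\lambda$ has the stated size.

By \eqref{eq:ode} and induction, $\theta^jf_s$ is $y^{\lfloor j/2\rfloor}$ times the $j$-th term (counted from $0$) of the sequence $f_s,\theta f_s,u_sf_s,u_s\theta f_s,\ldots$, plus a combination of the earlier terms with coefficients independent of $s$. So the Wronskian of the $f_s$, $s\in\mathcal S$, is $y^{h(h-1)}D$. Collecting the powers of $z$ and $1-z$ gives the factorisation of $W_h$, with $P$ as in \eqref{eq:P}.

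Finally, multiply row $s$ of $D$ by $(1-z)^s$ and each of the $h$ columns containing $\theta$ by $1-z$. The entries of row $s$ become polynomials in $z$, $Uz^\nu$ and $V$. Their degree in $z$ is at most $s+1$ in those columns and at most $s$ in the others. As $\sum_{s\in\mathcal S}s=2hr$, $P$ is a polynomial of the stated degree. By Gauss's lemma, it has the same content as $W_h$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
Let $(U,V)\neq(0,0)$, $0<z_0<1$ and $h+1\le r/50$. Then $W_h$ and $W_{h+1}$ do not both vanish at $z_0$.
\end{lemma}

\begin{proof}
First, $f_{r-1}$ and $f_{r+1}$ do not both vanish at $z_0$. Otherwise \eqref{eq:rec} would give $f_r=0$ there, and then $f_1=f_0=0$. This forces $U=V=0$, since $f_0=Uz^\nu-V$ and $f_1=Uz^\nu(x+\nu)-V(x-\nu)$. As $U$ and $V$ are arbitrary, it also follows that $A_{r+1}B_{r-1}\ne A_{r-1}B_{r+1}$.

Next, let $(S,T)\neq(0,0)$ be a pair of polynomials of degree at most $k$. We claim that
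\[
\Phi=S(y)f_{r+1}+T(y)f_{r-1}
\]
vanishes at $z_0$ to order at most $2k+2$. We have $\Phi=Uz^\nu F(x)-V\tilde F(x)$, where $F$ is a polynomial and $\tilde F(x)=(-1)^{r+1}F(-x)$. By the first paragraph, $F\neq0$. So $z^\nu F$ and $\tilde F$ are linearly independent, and their Wronskian with respect to $\theta$ is $\pm z^\nu\Omega$, where
\[
\Omega=\nu F\tilde F+2y(F'\tilde F-F\tilde F')\ne0.
\]
This is an even polynomial in $x$, and hence a polynomial in $y$. At $z=1$, the function $\tilde F$ has order at least $-r-1-2k$, while $z^\nu F-\tilde F=Sf^-_{r+1}+Tf^-_{r-1}$ has order at least $r-2k$. Thus $\Omega$ has a pole of order at most $4k+2$ there, and its degree in $y$ is at most $2k+1$. Since $dy/dz\ne0$ at $z_0$, the Wronskian vanishes at $z_0$ to order at most $2k+1$. The claim follows.

Now suppose that $W_h$ and $W_{h+1}$ vanish at $z_0$. Then there are non-zero pairs $(S_1,T_1)$ and $(S_2,T_2)$, of degrees at most $h-1$ and $h$, for which $\Phi_1$ and $\Phi_2$ vanish to orders at least $2h$ and $2h+2$. Both functions $(S_1T_2-S_2T_1)f_{r\pm1}$ vanish to order at least $2h$. So the same is true of $S_1T_2-S_2T_1$, which has degree less than $2h$ and is therefore zero. Hence both pairs are polynomial multiples of one coprime pair, of some degree $k\le h-1$. By the claim, $\Phi_2$ vanishes to order at most $(h-k)+2k+2\le2h+1$, a contradiction.
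\end{proof}

\noindent{\bf Notation.} For the rest of the paper, we fix a real number $\delta$ with
\begin{equation}\label{eq:delta}
0<\delta\le\min\{1/50,\ 1/(14n)\}.
\end{equation}
We take $r$ large and $h\in\{\lfloor\delta r\rfloor-1,\lfloor\delta r\rfloor\}$. For integers $p$ and $q\ge1$, we put
\[
\Delta=a^{2hr+h}P(b/a,q,p)\in\mathbb Z[1/n].
\]
By Lemma~\ref{lem:nonzero}, $\Delta\ne0$ for at least one of the two values of $h$. All $O$- and $o$-estimates below refer to $r\to\infty$. They are effective and depend only on $a$, $b$, $\nu$ and $\delta$, not on $p$ or $q$.

\section{Arithmetic Properties of the Wronskian}

We begin with the large primes. Part~(a) of the next lemma recovers Chudnovsky's saving. Part~(b) is the source of our improvement.

\begin{lemma}\label{lem:large}
Let $\ell>n$ be prime. Let $k$ be the integer with $0<k<\ell/2$ and $k\equiv\pm\nu\pmod\ell$, and let $\bar r$ be the least non-negative residue of $r$ modulo $\ell$.

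\noindent{\rm(a)} If $\ell-k<\bar r<\ell-1$, then $v_\ell(\Delta)\ge2h$.

\noindent{\rm(b)} If $i=\min\{\bar r-k,\ \ell-k-1-\bar r\}$ is positive, then $v_\ell(\Delta)\ge h-(i+1)/2$.
\end{lemma}

\begin{proof}
Since $P$ and $W_h$ have the same content, it suffices to prove these bounds for the coefficients of $W_h$.

(a) We show that
\begin{equation}\label{eq:lucas}
A_s\equiv B_s\equiv0\pmod\ell\qquad\text{if }\bar s\ge\ell-k.
\end{equation}
The residues of $s+\nu$ and $s-\nu$ are $\bar s-k$ and $\bar s+k-\ell$ in some order, so their sum is less than $\bar s$. The residues of $s-j$ and $j$ have sum at least $\bar s$. By Lucas's theorem, $\ell$ divides $\binom{s\pm\nu}{s-j}\binom{s\mp\nu}{j}$ for every $j$, which proves \eqref{eq:lucas}. Taking $s=r\pm1$, we see that $\ell$ divides every column of $W_h$.

(b) Let $\mathbf f_s$ be the reduction of $(1-z)^{-s}(A_s,B_s)$ in $\mathbb F_\ell(z)^2$. These vectors satisfy \eqref{eq:rec} when $\ell\nmid s$.

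If $i=\bar r-k$, put $s_0=r-i$. The last term of \eqref{eq:rec} vanishes for $s=s_0$, and $\ell\nmid s(s+1)$ for $s_0\le s\le r$. So we can run the recurrence upwards from $\mathbf f_{s_0}$ alone. Otherwise put $s_0=r+i$. Then $\mathbf f_{s_0+1}=0$ by \eqref{eq:lucas}, and $s(s^2-\nu^2)$ is a unit modulo $\ell$ for $r\le s\le s_0$. So we can run the recurrence downwards from $\mathbf f_{s_0}$ alone.

In both cases, $\mathbf f_{r\pm1}=C^\pm(x)\mathbf f_{s_0}$, where $C^\pm\in\mathbb F_\ell[x]$ have degree at most $i+1$ and are both even or both odd. Hence
\[
S(y)\mathbf f_{r+1}+T(y)\mathbf f_{r-1}=0
\]
for some $S,T\in\mathbb F_\ell[y]$, not both zero, of degree at most $(i+1)/2$. Multiplying by powers of $y$ gives at least $h-(i+1)/2$ independent $\mathbb F_\ell$-linear relations between the functions $g_j^\pm$. After a change of basis in $\mathrm{GL}_{2h}(\mathbb Z_\ell)$, that many of the functions have all their coefficients divisible by $\ell$. So do the corresponding columns of $W_h$.
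\end{proof}

\begin{lemma}\label{lem:small}
If $\ell$ is a prime dividing $n$, then
\[
v_\ell(\Delta)\ge-2h(r+1)(e_\ell-d_\ell)-h^2(e_\ell+d_\ell).
\]
\end{lemma}

\begin{proof}
We drop the subscript $\ell$ and denote the right-hand side by $M$. Let $\zeta\in\overline{\mathbb Q}_\ell$ satisfy $v(\zeta)=0$ and $v(1-\zeta)=d$. In the $g_i^\pm$, substitute $\zeta(1+w)$ for $z$, $q(1+w)^\nu$ for $Uz^\nu$ and $p$ for $V$. The entries of $W_h$ at the point $(\zeta,q,p)$ are then the coefficients of $w^j$, $0\le j<2h$, in the resulting power series.

Put $v^*(\sum c_jw^j)=\inf_j(v(c_j)+je)$. For every integer $s$ we have
\[
v\left(\binom{s\pm\nu}{j}\right)=-jv(n)-v(j!)\ge-je.
\]
So $v^*((1+w)^\nu)=0$. Also $v^*(z^{\pm1})=0$ and $v^*(1-z)\ge d$. The second sum in \eqref{eq:A} now shows that $v^*(A_s)$ and $v^*(B_s)$ are at least $-s(e-d)$.

Let $Y=1/y=z+z^{-1}-2$. The $g_i^\pm$ are the products of the polynomials $z^{h-1}Y^i$, $0\le i<h$, with the two functions $(1-z)^{r+1}f_{r\pm1}$. Each of these two functions has $v^*\ge-(r+1)(e-d)$. We may replace $Y^i$ by $(Y-Y(\zeta))^i$ without changing the determinant, and
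\[
v^*(Y-Y(\zeta))=v^*\left(\frac{(z-\zeta)(z\zeta-1)}{z\zeta}\right)\ge e+d.
\]
Taking the coefficient of $w^j$ costs at most $je$. So the valuation of $W_h$ at $(\zeta,q,p)$ is at least
\[
-2h(r+1)(e-d)+h(h-1)(e+d)-h(2h-1)e.
\]
By Lemma~\ref{lem:identity}, subtracting $h(2h-1)d$ gives $v(P(\zeta,q,p))\ge M$.

Write $P(z,q,p)=\sum b_j(1-z)^j$. The residue field of $\overline{\mathbb Q}_\ell$ is infinite, so we can choose $\zeta$ with $v(P(\zeta,q,p))=\min_j(v(b_j)+jd)$. Hence $v(b_j)+jd\ge M$ for all $j$. The lemma follows, since $\Delta=\sum b_j(a-b)^ja^{2hr+h-j}$ and $v(a-b)\ge d$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $\Delta\ne0$, then
\[
\log|\Delta|\ge2hr(\log\mathcal N-\chi_n)+h^2\left(\log\frac{\mu_n}{n\mathcal N\delta^2}+1.36\right)-o(r^2).
\]
\end{proposition}

\begin{proof}
We estimate $\log|\Delta|=\sum_\ell v_\ell(\Delta)\log\ell$. The terms with $\ell\nmid n$ are non-negative. By Lemma~\ref{lem:small}, those with $\ell\mid n$ contribute at least
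\begin{equation}\label{eq:c1}
-2hr\log(n\mu_n/\mathcal N)-h^2\log(n\mu_n\mathcal N)-O(r).
\end{equation}

Let $\beta$ run over the $\varphi(n)/2$ fractions $j/n$ with $0<j<n/2$ and $(j,n)=1$, and write $\langle\,\cdot\,\rangle$ for the average over $\beta$. For a prime $\ell>n$, the integer $k$ of Lemma~\ref{lem:large} is $\beta\ell+O(1)$, where $\beta=j/n$ is determined by $j\ell\equiv\pm m\pmod n$. So each $\beta$ belongs to two reduced classes modulo $n$.

Let $\psi=\Gamma'/\Gamma$. M\"obius inversion of Gauss's formula $\sum_{j=1}^n(\psi(1)-\psi(j/n))=n\log n$, and the reflection formula $\psi(1-\beta)-\psi(\beta)=\pi\cot\pi\beta$, give
\begin{equation}\label{eq:psi}
\begin{split}
\langle2\psi(1)-\psi(\beta)-\psi(1-\beta)\rangle&=2\log(n\mu_n),\\
\langle\psi(1)-\psi(1-\beta)\rangle&=\log(n\mu_n)-\chi_n.
\end{split}
\end{equation}

We sort the primes according to $\beta$ and $c=\lfloor r/\ell\rfloor$, and apply the prime number theorem for progressions modulo $n$, which is effective, for each fixed $c$. This suffices for a lower bound, as all the contributions are non-negative and the series over $c$ converge.

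Up to $O(1)$ primes for each $c$, Lemma~\ref{lem:large}(a) applies when $c+1-\beta<r/\ell<c+1$. By \eqref{eq:psi}, these primes contribute, up to $o(r^2)$, at least
\begin{equation}\label{eq:c2}
2hr\left\langle\sum_{c\ge0}\left(\frac1{c+1-\beta}-\frac1{c+1}\right)\right\rangle
=2hr\bigl(\log(n\mu_n)-\chi_n\bigr).
\end{equation}

Likewise, Lemma~\ref{lem:large}(b) applies when $c+\beta<r/\ell<c+1-\beta$. On the two halves of this range, $i$ is $r-(c+\beta)\ell+O(1)$ and $(c+1-\beta)\ell-r+O(1)$ respectively. On each half it runs from $0$ to $I=(1-2\beta)r/(2c+1)$. We have
\[
\int_0^I\max\{h-i/2,0\}\,di=h^2\omega\left(\frac I{2h}\right),\qquad
\omega(t)=\begin{cases}2t-t^2&(0\le t\le1),\\ 1&(t\ge1).\end{cases}
\]
So these primes contribute at least $h^2\langle\Sigma_\beta\rangle-o(r^2)$, where
\[
\Sigma_\beta=\sum_{c\ge0}\left(\frac1{c+\beta}+\frac1{c+1-\beta}\right)\omega\left(\frac{L}{c+1/2}\right),
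\qquad L=\frac{1-2\beta}{4\delta}.
\]
Note that $1-2\beta\ge1/n$, so $L\ge7/2$ by \eqref{eq:delta}.

Write the first factor in $\Sigma_\beta$ as $2/(c+1/2)+\epsilon_c$, where
\[
\epsilon_c=\frac{(1-2\beta)^2}{(2c+1)(c+\beta)(c+1-\beta)}>0.
\]
The function $H(t)=\omega(L/t)/t$ is convex, and it equals $1/t$ for $t\le L$. By the trapezium rule,
\[
\sum_{c\ge0}H(c+\tfrac12)\ge2+\frac23+\frac25+\frac17+\int_{7/2}^\infty H(t)\,dt>\log L+3.4567,
\]
since the integral is $\log(2L/7)+3/2$. Next, $\omega(L/(c+1/2))=1$ for $c\le3$. For $c\ge4$ we have $\epsilon_c\le\frac14(1-2\beta)^2(c^{-2}-(c+1)^{-2})$. Hence
\[
\sum_{c=0}^3\epsilon_c\ge2\psi(\tfrac12)-\psi(\beta)-\psi(1-\beta)-\frac{(1-2\beta)^2}{64}.
\]
As $\psi(1/2)=\psi(1)-2\log2$ and $6.9134-8\log2>1.368$, we obtain
\[
\Sigma_\beta>2\log\frac{1-2\beta}{\delta}-\frac{(1-2\beta)^2}{64}+1.368+2\psi(1)-\psi(\beta)-\psi(1-\beta).
\]
The function $2\log t-t^2/64$ increases on $(0,1]$, so we may replace $1-2\beta$ by $1/n$ in the first two terms. Since $1/(64n^2)<0.002$, \eqref{eq:psi} gives
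\[
\langle\Sigma_\beta\rangle>2\log(\mu_n/\delta)+1.36.
\]
Adding this contribution to \eqref{eq:c1} and \eqref{eq:c2} completes the proof.
\end{proof}

\section{Analytic Properties of the Wronskian}

In this section $z=b/a$. We put
\[
\alpha=(a/b)^\nu,\qquad\rho=x+\sqrt{x^2-1}=\frac{a^{1/2}+b^{1/2}}{a^{1/2}-b^{1/2}}=(QE)^{1/2}.
\]
We first interpolate $f_s^\pm$ in the index $s$.

\begin{lemma}\label{lem:hol}
There are bounded holomorphic functions $F^\pm$ on the half-plane $\operatorname{Re}s>0$ such that $f_s^\pm=\rho^{\pm s}F^\pm(s)$ for all integers $s\ge1$.
\end{lemma}

\begin{proof}
For $f_s^-$ we use \eqref{eq:rem}. The quantity raised to the power $s$ there lies in $[0,1/\rho]$. The product of the binomial coefficients is a constant multiple of $\Gamma(s+1-\nu)\Gamma(s+1+\nu)/\Gamma(s+1)^2$, which is bounded on the half-plane by Stirling's formula.

For $f_s^+$, Rodrigues' formula gives
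\[
f_s^+=\frac{z^\nu}{2\pi\mathrm i}\oint\left(\frac{t^2-1}{2(t-x)}\right)^s\left(\frac{t+1}{t-1}\right)^\nu\frac{dt}{t-x},
\]
where the contour encircles $x$ in $\mathbb C\setminus[-1,1]$. We expand it to the circle $t=x+\sqrt{x^2-1}\,e^{\mathrm i\phi}$, together with both sides of the slit $[1/\rho,1]$. The singularity at $t=1$ is integrable because $\nu<1$. The quantity raised to the power $s$ equals $x+\sqrt{x^2-1}\cos\phi$ on the circle and lies in $[0,1/\rho]$ on the slit. So it lies in $[0,\rho]$ throughout, and the result follows.
\end{proof}

\begin{proposition}\label{prop:upper}
Put $K=\log(\rho^2/(4.2\delta))>0$. If $r_0$ is a real number with $|\alpha-p/q|\le\alpha\rho^{-2r_0}$, then
\begin{multline*}
\log|\Delta|\le2h\bigl(\log q-r_0\log\rho+r\log(a-b)\bigr)
+h^2\left(\log\frac{\rho^2+\rho^{-2}}{\delta}-1.22\right)\\
+\frac{(r_0-r)^2\log^2\rho}{K}+O(r\log r).
\end{multline*}
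\end{proposition}

\begin{proof}
By \eqref{eq:P},
\begin{equation}\label{eq:DeltaD}
|\Delta|=\frac{|\lambda|}{G(2h)}(a-b)^{2hr+h}|D|,
\end{equation}
where $D$ is evaluated with $U=q\alpha$ and $V=p$. For these values,
\[
f_s=(q\alpha-p)f_s^++q\alpha f_s^-.
\]
Number the rows by $s_k=r-2h+1+2k$, $0\le k<2h$. For a set $\mathcal A$ of row numbers with complement $\mathcal B$, let $D_{\mathcal A}$ be the determinant formed with $f^+$ in the rows from $\mathcal A$ and $f^-$ in those from $\mathcal B$. By multilinearity,
\begin{equation}\label{eq:multi}
|D|\le(q\alpha)^{2h}\sum_{j=-h}^{h}\rho^{-2r_0(h+j)}\sum_{|\mathcal A|=h+j}|D_{\mathcal A}|.
\end{equation}

We first bound a single $D_{\mathcal A}$, with $|\mathcal A|=h+j$. Put $R=r^2-1$ and
\[
\xi=\bigl((s+1/2)^2-r^2\bigr)/R.
\]
For $|\xi|\le1$, this defines $s$ as a holomorphic function of $\xi$ with $\operatorname{Re}s\ge1/2$ and $s=O(r)$. By column operations, we replace $u_s^i$ with $R^i\xi^i$. We then remove the powers of $R$ from the columns and the factors $\rho^{\pm s_k}$ from the rows. By Lemma~\ref{lem:hol} and \eqref{eq:der}, each remaining entry is a holomorphic function of $\xi$ on $|\xi|\le1$, of size $O(r)$, evaluated at the point $\xi_k$ corresponding to $s_k$.

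Regard the $\xi_k$ as variables. The remaining determinant is at most $e^{O(r\log r)}$ on the closed unit polydisc. It vanishes when $\xi_k=\xi_{k'}$ for two rows both in $\mathcal A$ or both in $\mathcal B$. We apply Schwarz's lemma to the last variable, dividing by the Blaschke product for the earlier points of the same set and moving that variable to the unit circle. We then do the same for the preceding variable, and so on. This bounds the determinant by
\[
e^{O(r\log r)}\prod\left|\frac{\xi_k-\xi_{k'}}{1-\xi_k\xi_{k'}}\right|,
\]
where the product is over the $h^2+j^2-h$ pairs $k<k'$ within $\mathcal A$ or within $\mathcal B$. As $h\le r/50$, we have $|\xi_k|<0.082$ for large $r$. So each factor is at most
\[
\frac{2(k'-k)(2r+4h)}{R(1-0.082^2)}\le\frac{4.2\,r(k'-k)}{R}.
\]
Let $\mathcal V(\mathcal A)$ be the product of $k'-k$ over the pairs $k<k'$ in $\mathcal A$. Restoring the factor $R^{h(h-1)}$ and the powers of $\rho$, we find that
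\begin{multline}\label{eq:DA}
|D_{\mathcal A}|\le e^{O(r\log r)}(4.2r)^{h^2}(4.2/r)^{j^2}\rho^{2j(r-2h+1)}\\
\times\mathcal V(\mathcal A)\mathcal V(\mathcal B)\prod_{k\in\mathcal A}\rho^{2k}\prod_{k\in\mathcal B}\rho^{-2k}.
\end{multline}

The sum over $\mathcal A$ can be evaluated exactly:
\begin{multline}\label{eq:vdm}
\sum_{|\mathcal A|=h+j}\mathcal V(\mathcal A)\mathcal V(\mathcal B)\prod_{k\in\mathcal A}\rho^{2k}\prod_{k\in\mathcal B}\rho^{-2k}\\
=G(h+j)G(h-j)\rho^{2j(2h-1)}(\rho^2+\rho^{-2})^{h^2-j^2}.
\end{multline}
Indeed, the right-hand side is the absolute value of the confluent Vandermonde determinant with rows $0\le k<2h$ and columns $k^i(-\rho^2)^k$ ($0\le i<h+j$) and $k^i\rho^{-2k}$ ($0\le i<h-j$). The left-hand side is its Laplace expansion along the first $h+j$ columns, in which the factors $(-1)^k$ give all the terms the same sign.

Now $\log G(k)=\frac12k^2(\log k-\frac32)+O(r\log r)$ for $0\le k\le2h$. Also
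\[
(1+t)^2\log(1+t)+(1-t)^2\log(1-t)\le3t^2\qquad(|t|\le1),
\]
because the second derivative of the left-hand side is $6+2\log(1-t^2)$. Taking $t=j/h$ gives
\[
\log\bigl(G(h+j)G(h-j)\bigr)\le h^2(\log h-\tfrac32)+j^2\log h+O(r\log r).
\]
We combine this with \eqref{eq:multi}, \eqref{eq:DA} and \eqref{eq:vdm}, and use $h\le\delta r$ in the coefficient of $j^2$. The result is
\begin{multline*}
\log|D|\le2h(\log q-r_0\log\rho)+h^2\left(\log\bigl(4.2rh(\rho^2+\rho^{-2})\bigr)-\tfrac32\right)\\
+\max_j\bigl(2j(r-r_0)\log\rho-Kj^2\bigr)+O(r\log r).
\end{multline*}
The maximum is at most $(r_0-r)^2\log^2\rho/K$. Finally,
\[
\log\bigl(|\lambda|/G(2h)\bigr)=h^2\bigl(3-\log(64h^2)\bigr)+O(r\log r)
\]
and $\log(4.2/64)+3/2<-1.22$. So the proposition follows from \eqref{eq:DeltaD}.
\end{proof}

\section{A Diophantine Lemma}

We now compare the two bounds. Suppose that $E>1$, and put $\kappa_0=\log Q/\log E$ and $\sigma=(\kappa_0-1)/(\kappa_0+1)$. Since $\mathcal N\le a-b$, we have
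\begin{equation}\label{eq:sigma}
E=\rho^{1-\sigma},\qquad\rho^\sigma=e^{\chi_n}(a-b)/\mathcal N\ge e^{\chi_n},\qquad0<\sigma<1.
\end{equation}

\begin{lemma}\label{lem:dioph}
Let $\delta$ satisfy \eqref{eq:delta}, let $\tau\in\{0,\sigma\}$, and put
\[
K=\log\frac{\rho^2}{4.2\delta},\qquad
\Lambda=\log\frac{\mu_n}{n\mathcal N\delta(\rho^2+\rho^{-2})}+2.58.
\]
Suppose that
\begin{equation}\label{eq:eta}
0<\eta<\frac{\delta(\Lambda+\tau^2K)}{2(1+\tau\delta K/\log\rho)},
\end{equation}
and put $\kappa=(\log Q-\eta)/(\log E+\eta)$. Then there is an effectively computable $c>0$ such that $|\alpha-p/q|>c|q|^{-\kappa-1}$ whenever $p,q\in\mathbb Z$ and $q\ne0$.
\end{lemma}

\begin{proof}
We may assume that $q\geq1$. Suppose that $|\alpha-p/q|\le\alpha\rho^{-2r_0}$, where $r_0$ is large. Put
\[
r=\left\lfloor\frac{r_0}{1+\tau\delta K/\log\rho}\right\rfloor
\]
and choose $h$ so that $\Delta\ne0$. Then $(r_0-r)\log\rho=\tau Kh+O(1)$. We compare Propositions~\ref{prop:lower} and~\ref{prop:upper}, divide by $2h$ and use \eqref{eq:sigma}. This gives
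\begin{align*}
\log q&\ge(r_0-\sigma r)\log\rho+\frac{h\Lambda}2-\frac{(r_0-r)^2\log^2\rho}{2hK}-o(r)\\
&=r_0\log E+\frac h2\bigl(\Lambda+(2\sigma-\tau)\tau K\bigr)-o(r).
\end{align*}
For both values of $\tau$, we have $(2\sigma-\tau)\tau=\tau^2$. So by \eqref{eq:eta},
\[
\log q\ge r_0(\log E+\eta)
\]
once $r_0$ exceeds an effectively computable bound.

In particular, $p/q\ne\alpha$, as otherwise $r_0$ could be taken arbitrarily large. So we can define $r_0$ by $|\alpha-p/q|=\alpha\rho^{-2r_0}$. If $r_0$ exceeds the bound, then $|\alpha-p/q|>(QE)^{-r_0}\ge q^{-\kappa-1}$. If not, then $|\alpha-p/q|$ exceeds an effectively computable positive constant.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:gen}}

For Theorem~\ref{thm:main}, we take $\nu=1/3$. Then $\mu_3=\sqrt3$, $\mathcal N=3^d$ and $\chi_3=\pi\sqrt3/6$. The hypothesis $\kappa_0\le2$ means that $\sigma\le1/3$. We apply Lemma~\ref{lem:dioph} with $\tau=\sigma$ and
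\[
\delta=2\eta=2\cdot3^{-d}\rho^{-2(1-\sigma^2)/(1+\sigma^2)}\le2\cdot3^{-d}\rho^{-8/5}.
\]

We first check that $\delta\le1/50$. By \eqref{eq:sigma}, $\rho>15\bigl(3^{-d}(a-b)\bigr)^3\ge15$. This suffices if $d\ge1$, and also if $d=0$ and $a-b\ge2$. If $a-b=1$, then $\rho>15$ forces $a\ge5$. So $\rho\ge(2+\sqrt5)^2$ and $\rho^{8/5}>100$, as required.

For this $\delta$, we have
\[
K=\frac{4\log\rho}{1+\sigma^2}+\log\frac{3^d}{8.4},\qquad
\Lambda>2.03-\log2-\frac{4\sigma^2\log\rho}{1+\sigma^2},
\]
because $2.58-\frac12\log3-\log(1+15^{-4})>2.03$. Hence
\[
\Lambda+\sigma^2K>2.03-\log2-\tfrac19\log8.4>1.1.
\]
Also $K<4\log\rho$, so $1+\sigma\delta K/\log\rho<1.03$. The right-hand side of \eqref{eq:eta} therefore exceeds $1.1\eta/1.03>\eta$. This proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:gen}, we take $\tau=0$ and $\delta=\eta=1/(n\rho)^2$. We have $\chi_3>0.9$ and $\chi_4=\pi/2$, while for $n\ge5$,
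\[
\chi_n\ge\frac{\pi\cot(\pi/n)}{n-1}\ge\frac{n\cos(\pi/n)}{n-1}>1.
\]
So $\rho^2>e^{1.8}>6$ by \eqref{eq:sigma}, and \eqref{eq:delta} holds. Since $\mathcal N\le n\mu_n$, we have
\[
\Lambda\ge2.58-\log(1+\rho^{-4})>2.5.
\]
Thus $\delta\Lambda/2>\eta$, and Lemma~\ref{lem:dioph} gives Theorem~\ref{thm:gen}.

\section{Proof of Corollary~\ref{cor:main}}

For each row of Table~1, $(a/b)^{1/3}$ is a rational multiple of $\sqrt[3]k$ or of $1/\sqrt[3]k$. Explicitly, the seven values of $a/b$ are
\[
2\left(\frac45\right)^3,\quad\frac13\left(\frac32\right)^3,\quad\frac1{15}\left(\frac52\right)^3,\quad
\frac{30}{3^3},\quad\frac{4^3}{52},\quad\frac{4^3}{60},\quad\frac{70}{4^3}.
\]
Taking a rational multiple or a reciprocal changes only the constant in an irrationality measure, and does so effectively. So it remains to evaluate the quantities in Theorem~\ref{thm:main}. They are given in Table~2, rounded to the digits shown, and they yield the upper bounds for $\kappa$ in Table~1.

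\begin{table}[ht]
\begin{center}
\begin{tabular}{||c|c|c|c|c||}\hline
$k$ & $d$ & $\log Q$ & $\log E$ & $\eta$\\ \hline
$2$  & $1$ & $6.034789$ & $4.220990$ & $0.000022$\\ \hline
$3$  & $0$ & $4.432394$ & $2.618595$ & $0.002079$\\ \hline
$15$ & $0$ & $5.491763$ & $3.677964$ & $0.000208$\\ \hline
$30$ & $0$ & $4.543793$ & $2.729993$ & $0.001625$\\ \hline
$52$ & $1$ & $3.866044$ & $2.052245$ & $0.002477$\\ \hline
$60$ & $0$ & $5.033774$ & $3.219974$ & $0.000557$\\ \hline
$70$ & $1$ & $4.705626$ & $2.891826$ & $0.000379$\\ \hline
\end{tabular}
\end{center}
\caption{Values used for Corollary~\ref{cor:main}}
\end{table}

\begin{thebibliography}{99}

\bibitem{Baker} A. Baker, \emph{Rational approximations to $\sqrt[3]{2}$ and other algebraic numbers}, Quart. J. Math. Oxford (2) \textbf{15} (1964), 375--383.

\bibitem{Benn} M. A. Bennett, \emph{Explicit lower bounds for rational approximation to algebraic numbers}, Proc. London Math. Soc. (3) \textbf{75} (1997), 63--78.

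\bibitem{BM} E. Bombieri and J. Mueller, \emph{On effective measures of irrationality for $\sqrt[r]{a/b}$ and related numbers}, J. Reine Angew. Math. \textbf{342} (1983), 173--196.

\bibitem{Brown} F. Brown, \emph{Mellin transforms, transfinite diameter and rational approximations of integrals}, arXiv:2604.20741.

\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{Arithmetic holonomy bounds and effective Diophantine approximation}, arXiv:2510.04156.

\bibitem{Chud} G. V. Chudnovsky, \emph{On the method of Thue--Siegel}, Ann. of Math. (2) \textbf{117} (1983), 325--382.

\bibitem{Crum} M. M. Crum, \emph{Associated Sturm--Liouville systems}, Quart. J. Math. Oxford (2) \textbf{6} (1955), 121--127.

\bibitem{Easton} D. Easton, \emph{Effective irrationality measures for certain algebraic numbers}, Math. Comp. \textbf{46} (1986), 613--622.

\bibitem{Lau} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.

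\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., Providence, 1975.

\bibitem{V1} P. M. Voutier, \emph{Rational approximations to $\sqrt[3]{2}$ and other algebraic numbers revisited}, J. Th\'eor. Nombres Bordeaux \textbf{19} (2007), 263--288.

\bibitem{V2} P. M. Voutier, \emph{Improved constants for effective irrationality measures from hypergeometric functions}, arXiv:2111.01044.

\bibitem{Zud} W. Zudilin, \emph{A determinantal approach to irrationality}, Constr. Approx. \textbf{45} (2017), 301--310.

\end{thebibliography}

\end{document}
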